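\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,mathrsfs}
\usepackage[linktocpage=true,colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
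\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ptr}{ptr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HP}{HP}

\begin{document}

\title[Non-rational Vertex Algebras and Braiding Maps]{Non-rational Vertex Algebras and Logarithmic Braiding Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The logarithms in an operator product expansion are governed by a nilpotent operator, the braiding map. We prove that they cannot be avoided once semisimplicity fails: a strongly finite vertex operator algebra with a rigid module category is rational if and only if its braiding maps vanish, if and only if $L_0$ is diagonalizable. This follows from a logarithmic version of Verlinde's theorem, which identifies the fusion algebra of any modular tensor category with the Jacobian ring of the nilpotent part of $L_0$. The same method shows that a finite-dimensional Hopf algebra of finite exponent in characteristic zero is semisimple, answering a question of Etingof and Gelaki.
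\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

The simplest source of logarithms is the Euler equation $zf'(z)=Lf(z)$, where $L$ is an operator on a finite-dimensional complex vector space. If $L=L_s+N$ is the Jordan decomposition and $\zeta=\log z$, the solutions are
\[
f(z)=z^{L_s}e^{\zeta N}v\,.
\]
Thus logarithms occur exactly when the space is not a semisimple $\CC[L]$-module. For an algebra larger than $\CC[L]$, there is no reason why a single operator should detect the failure of semisimplicity. We will show that in conformal field theory the Virasoro operator $L_0$ does detect it.

In an ordinary vertex algebra, the fields contain no logarithms. Bakalov and Villarreal \cite{BV1} defined \emph{logarithmic vertex algebras}, whose fields have the form
\begin{equation}\label{e1.1}
Y(a,z)b=\sum_{n\in\ZZ}\mu_{(n)}\bigl(z^{-n-1}e^{-\zeta\sS}(a\otimes b)\bigr)
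\end{equation}
for a locally nilpotent operator $\sS$, called the \emph{braiding map} (see also \cite{BV3}). Everything that separates their theory from the ordinary one is carried by $\sS$. For instance, they proved in \cite{BV2} that a filtered logarithmic vertex algebra degenerates to a non-local Poisson vertex algebra, and the non-local part of its bracket is given by $\sS$. This raises the question of when the braiding map is forced to be non-zero.

In logarithmic conformal field theory, logarithmic fields arise from the modules of an ordinary vertex operator algebra $V$. Let $N$ be the nilpotent part of $L_0$. For $V$-modules $X,Y$ with fusion product $X\otimes Y$, set
\begin{equation}\label{e1.2}
\sS_{X,Y}:=N_X\otimes 1+1\otimes N_Y-N_{X\otimes Y}\,.
\end{equation}
The universal intertwining operator with values in $X\otimes Y$ then satisfies
\begin{equation}\label{e1.3}
\cY(a,z)b=e^{-\zeta\sS_{X,Y}}\bigl(\cY(a,z)b\big|_{\zeta=0}\bigr),
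\end{equation}
in analogy with \eqref{e1.1}. We call $\sS_{X,Y}$ the \emph{braiding map} of $X$ and $Y$.

Gurarie \cite{Gu} observed that logarithms go together with Jordan blocks of $L_0$, and therefore with modules that are not semisimple. It has since become customary to call every non-semisimple theory ``logarithmic'' (see e.g.\ \cite{CG,CR}). The converse implication suggested by this name holds in the standard examples, but we are not aware of a general proof. Our first result supplies one. Recall that $V$ is \emph{strongly finite} if it is $\ZZ_+$-graded, simple, self-contragredient and $C_2$-cofinite.

\begin{theorem}\label{thm1.1}
Let\/ $V$ be a strongly finite vertex operator algebra whose category of modules is rigid. Then the following are equivalent$:$
\begin{enumerate}
\item[(i)] $V$ is rational$;$
\item[(ii)] $L_0$ is diagonalizable on all modules in the block of\/ $V;$
\item[(iii)] $\sS_{X,Y}=0$ for all irreducible modules $X,Y$, that is, the operator products of irreducible modules contain no logarithms.
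\end{enumerate}
Moreover, $L_0$ has a non-trivial Jordan block in every non-semisimple block of the category of\/ $V$-modules.
\end{theorem}

We deduce this from a statement that measures how non-degenerate $N$ has to be. The modules of $V$ form a modular tensor category $\cC$, not necessarily semisimple \cite{Mc}. Any such $\cC$ is the category of modules over a finite-dimensional algebra $A$, and the unipotent part of its twist is $e^{2\pi\ii N}$ for a nilpotent element $N$ of the center $Z(A)$. Regard $N$ as a Landau--Ginzburg potential on $A$, and let $\HH(A,N)$ be the cohomology of
\[
\bigoplus_{n\in\ZZ_+}\Hom_\CC(A^{\otimes n},A)
\]
with respect to the Hochschild differential plus the insertion of $N$. For a polynomial algebra and a potential with isolated critical points, this construction gives the usual Jacobian ring \cite{CT}. On the other hand, the Hopf link defines a homomorphism $\Phi$ from the fusion algebra $\Gr\cC$ to $Z(A)$.

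\begin{theorem}\label{thm1.2}
For every modular tensor category\/ $\cC$ over\/ $\CC$, the Hopf link induces an isomorphism\/ $\Gr\cC\cong\HH(A,N)$.
\end{theorem}

The precise formulation is Theorem \ref{thm3.2} below. When $\cC$ is semisimple, we have $N=0$ and $\HH(A,N)=Z(A)$, and we recover Verlinde's theorem that the $S$-matrix diagonalizes the fusion rules. In general $\Phi$ is known to be injective \cite{Sh1,GR}. The theorem shows that its image is complementary to a Jacobian ideal determined by $N$.

The same method settles a problem about Hopf algebras. Etingof and Gelaki \cite{EG1} defined the \emph{exponent} of a finite-dimensional Hopf algebra $H$ with antipode $S$ and counit $\epsilon$ as the least $n\ge1$ such that
\[
\sum h_{(1)}S^{-2}(h_{(2)})\cdots S^{-2n+2}(h_{(n)})=\epsilon(h)1\,,\qquad h\in H\,.
\]
They proved that in characteristic zero it is finite when $H$ is semisimple, and asked about the converse. The converse was known for pointed Hopf algebras and, more generally, under the dual Chevalley property \cite{EG2,LZ}. It was also known that the squared braiding of a braided finite tensor category is always quasi-unipotent \cite{E}.

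\begin{theorem}\label{thm1.3}
A finite tensor category over\/ $\CC$ is semisimple if and only if the squared braiding of its Drinfeld center has finite order. In particular, a finite-dimensional Hopf algebra of finite exponent over a field of characteristic zero is semisimple.
\end{theorem}

The idea behind the proofs is that the Hochschild complex of $\cC$ is attached to a torus (cf.\ \cite{SW}), and a torus can be rotated along either of two circles. One rotation is Connes' cyclic structure, and it detects the radical of $A$ by Goodwillie's theorem \cite{Go}. The other is generated by the twist. Modular invariance exchanges them.

Several ingredients of the algebraic argument come from earlier work. Burghelea \cite{Bu} showed that the cyclic structure of a group algebra degenerates on conjugacy classes of finite order, and we follow the pattern of his computation. Jara and \c{S}tefan \cite{JS} expressed the cyclic homology of a Hopf algebra as Hopf-cyclic homology with adjoint coefficients, and Shapiro \cite{Sha} studied the circle action on such coefficients. The rotation operators that we use appear in \cite{NS,HPT}, and resolutions equipped with homotopies go back to \cite{Ei}. For rational theories, fusion rings were related to potentials of a different kind in \cite{Ge,FT}.

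Some questions are left unanswered. We assume rigidity in Theorem \ref{thm1.1}; it is expected to hold for every strongly finite $V$ (see \cite{Mc}), but we do not prove this. We find Jordan blocks in each non-semisimple block, but we do not show that they occur on the projective cover of $V$ itself, which would give the vacuum a logarithmic partner. Finally, we have no lower bound on their size other than $2$.

Section \ref{sec2} collects the facts that we need about tensor categories, cyclic cohomology and vertex algebras. In Section \ref{sec3}, we state the main theorem and prove it by computing one cohomology group from two different resolutions. In Section \ref{sec4}, we derive Theorems \ref{thm1.1} and \ref{thm1.3} and work out the example of symplectic fermions.

The ground field is $\CC$, and $\ZZ_+=\{0,1,2,\dots\}$. The symbol $\otimes$ between objects of a tensor category denotes its monoidal product, while tensor powers of an algebra are taken over $\CC$. We write $X^*$ for the dual of an object and $M^\vee$ for the dual of a vector space.

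\section{Preliminaries}\label{sec2}

We first fix our notation for finite tensor categories, following \cite{EGNO}. Next we recall periodic cyclic cohomology, in a form that does not use degeneracy maps. The last subsection explains how modules of vertex algebras fit into this setting.

\subsection{Finite tensor categories}\label{sec2.1}

A \emph{finite tensor category} $\cA$ is a rigid $\CC$-linear monoidal category with simple unit $\one$, which is equivalent to the category of finite-dimensional left modules over a finite-dimensional algebra $A$. We fix such an equivalence and suppress the associativity and unit constraints. Endomorphisms of the identity functor are identified with elements of $Z(A)$. The primitive idempotents of $Z(A)$ decompose $A$ and $\cA$ into \emph{blocks}. We denote by $\Gr\cA$ the complexified Grothendieck ring.

In a \emph{pivotal} category, the two duals of an object are identified monoidally. We then have $\coev'_Y\colon\one\to Y^*\otimes Y$, in addition to $\ev_Y\colon Y^*\otimes Y\to\one$ and $\coev_Y\colon\one\to Y\otimes Y^*$. The \emph{partial trace} of $f\colon Y\otimes X\to Y\otimes X'$ is
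\[
\ptr_Y(f):=(\ev_Y\otimes1)(1\otimes f)(\coev'_Y\otimes1)\colon X\to X'.
\]

Given a braiding $c$, we write $m_{X,Y}:=c_{Y,X}c_{X,Y}$ for its square. A \emph{twist} is an automorphism $\theta$ of the identity functor such that
\begin{equation}\label{e2.1}
\theta_{X\otimes Y}=m_{X,Y}(\theta_X\otimes\theta_Y)\,.
\end{equation}
A pivotal braided category has the twist $\theta_X=\ptr_X(c_{X,X})$, and it is called \emph{ribbon} if $\theta_{X^*}=(\theta_X)^*$.

The \emph{Drinfeld center} $\cZ(\cA)$ consists of objects $W$ with a half-braiding $\gamma_Y\colon W\otimes Y\to Y\otimes W$. For a braided category $\cC$, there is a braided functor
\begin{equation}\label{e2.2}
\begin{split}
\cC\boxtimes\cC^{\mathrm{rev}}&\to\cZ(\cC)\,,\qquad X\boxtimes X'\mapsto X\otimes X',\\
\gamma_Y&=(c_{X,Y}\otimes1)(1\otimes c_{Y,X'}^{-1})\,.
\end{split}
\end{equation}
One says that $\cC$ is \emph{factorizable} if \eqref{e2.2} is an equivalence; this is the same as non-degeneracy of the braiding \cite{Sh2}. A \emph{modular tensor category} is a factorizable ribbon finite tensor category.

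\begin{proposition}\label{pro2.1}
Let\/ $\cA$ be a finite tensor category.
\begin{enumerate}
\item\label{f1} The tensor product is biexact, and a tensor product of non-zero objects or morphisms is non-zero. Projective and injective objects coincide, and they form a tensor ideal. Hence $\cA$ is semisimple if and only if\/ $\one$ is projective.
\item\label{f2} $\cZ(\cA)$ is a factorizable finite tensor category, and the forgetful functor $\cZ(\cA)\to\cA$ preserves projective objects.
\item\label{f3} The left adjoint\/ $\Ind$ of the forgetful functor is exact and preserves projective objects. As an object of $\cA$, $\Ind\one$ is the coend $\int^Y Y^*\otimes Y$.
\item\label{f4} If $\cA$ is factorizable, then $A$ is a symmetric algebra, i.e., $A\cong A^\vee$ as bimodules.
\item\label{f5} If $\cA$ is modular, it has a simple projective object.
\end{enumerate}
\end{proposition}

\begin{proof}
For \eqref{f1}, see \cite[Chapters 4 and 6]{EGNO}. For \eqref{f2}, see \cite{EO,ENO}.

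The first claim of \eqref{f3} holds because the forgetful functor is exact and preserves injective objects. The second is proved in \cite{DS}; see also \cite{Sh1}.

A factorizable category is unimodular \cite{ENO}, so its Nakayama functor is the double dual \cite{FSS}. In a braided category, the double dual is isomorphic to the identity functor. This gives \eqref{f4}.

Part \eqref{f5} is proved in \cite{GR}.
\end{proof}

\begin{lemma}\label{lem2.2}
Let $\theta$ be a twist on a braided finite tensor category. If all $m_{X,Y}$ are diagonalizable, then $\theta$ is diagonalizable.
\end{lemma}

\begin{proof}
Let $e^{n}$ be the unipotent part of $\theta$, with $n$ nilpotent. The two factors on the right of \eqref{e2.1} commute, so $n_{X\otimes Y}=n_X\otimes1+1\otimes n_Y$. Suppose that $n\ne0$. Take the largest $r\ge1$ with $n^r\ne0$, and an object $X$ with $n_X^r\ne0$. Then
\[
n_{X\otimes X}^{2r}=\binom{2r}{r}\,n_X^r\otimes n_X^r\ne0\,,
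\]
contrary to the choice of $r$.
\end{proof}

\subsection{Periodic cyclic cohomology}\label{sec2.2}

A \emph{mixed complex} is a graded vector space $M=\bigoplus_{n\in\ZZ_+}M^n$ with operators $d,h$ of degrees $1,-1$, such that $d^2=h^2=dh+hd=0$. Its \emph{periodic cohomology} $\HP(M)$ is the cohomology of $d+h$ on the direct sum $M$. There is a canonical map $H^0(M,d)\to\HP(M)$.

\begin{lemma}\label{lem2.3}
A morphism of mixed complexes that is a quasi-isomorphism for $d$ induces an isomorphism on\/ $\HP$. In particular, if $H^n(M,d)=0$ for $n>0$, then the canonical map is bijective.
\end{lemma}

\begin{proof}
The cone of the morphism is $d$-acyclic and bounded below. The top-degree component of a $(d+h)$-cocycle in the cone is $d$-closed, hence equal to $dy$ for some $y$. Subtracting $(d+h)y$ lowers the top degree, and after finitely many steps we reach zero. For the second claim, use the inclusion $H^0(M,d)\subset M$.
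\end{proof}

\begin{definition}\label{def2.4}
A \emph{paracyclic object} in an abelian category is a sequence of objects $C_n$ $(n\in\ZZ_+)$, with morphisms $d_0,\dots,d_n\colon C_n\to C_{n-1}$ and automorphisms $t$ of $C_n$, such that
\[
d_id_j=d_{j-1}d_i\;\;(i<j)\,,\qquad d_it=td_{i-1}\;\;(i\ge1)\,,\qquad d_0t=d_n\,.
\]
It is \emph{cyclic} if $t^{n+1}=1$ on $C_n$ for all $n$.
\end{definition}

Define the following operators on $C_n$:
\[
b=\sum_{i=0}^n(-1)^id_i\,,\quad b'=\sum_{i=0}^{n-1}(-1)^id_i\,,\quad
\tau=(-1)^nt\,,\quad \nu=\sum_{i=0}^n\tau^i\,.
\]
Let $\Cone(C)_n:=C_n\oplus C_{n-1}$, and set
\[
d(x,y)=\bigl(bx+(1-\tau)y,\,-b'y\bigr)\,,\qquad h(x,y)=(0,\nu x)\,.
\]

\begin{lemma}\label{lem2.5}
We have $d^2=h^2=0$, and $dh+hd$ acts on each summand $C_n$ as $1-t^{n+1}$.
\end{lemma}

\begin{proof}
Put $e_i=(-1)^id_i$. On $C_n$, the relations give $e_i=\tau^ie_0\tau^{-i}$ and $e_n=e_0\tau$; hence $\tau^ne_0=e_0\tau^{n+1}$. It follows that
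\[
b(1-\tau)=(1-\tau)b',\qquad
b'\nu=\sum_{i=0}^{n-1}\sum_{j=0}^n\tau^ie_0\tau^{j-i}=\nu b\,.
\]
Together with $b^2=(b')^2=0$ and $(1-\tau)\nu=1-t^{n+1}$, these identities prove the lemma.
\end{proof}

For a cyclic vector space $C$, we obtain a mixed complex $\bigoplus_n\Cone(C)_n^\vee$. We denote its periodic cohomology by $\HP(C)$.

\begin{example}\label{ex2.6}
For an $A$-bimodule $M$, let $\Tr M:=M/[A,M]$. The flip of factors gives an isomorphism $\Tr(M\otimes_AM')\cong\Tr(M'\otimes_AM)$. A bimodule map $\ep\colon M\to A$ therefore defines a cyclic vector space
\[
C_n(M):=\Tr\bigl(M^{\otimes_A(n+1)}\bigr).
\]
Here $d_i$ applies $\ep$ to the $i$-th factor, counted from $0$, and $t$ moves the last factor to the front.

When $\ep$ is the product $A\otimes_\CC A\to A$, this is the standard cyclic object $A^{\otimes(n+1)}$. Its $b'$-complex is acyclic, and its $b$-complex computes the Hochschild homology $\HH_n(A)$. Its periodic cohomology is the \emph{periodic cyclic cohomology} $\HP(A)$; see \cite{Lo}. The canonical map goes from the space of traces $(\Tr A)^\vee$ to $\HP(A)$.
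\end{example}

Goodwillie's theorem \cite[Theorem II.5.1]{Go} states that, in characteristic zero, periodic cyclic homology does not change when we divide by a nilpotent ideal. Applying it to the radical and dualizing, we obtain the following.

\begin{theorem}\label{thm2.7}
For a finite-dimensional algebra $A$, the classes of the characters of its simple modules form a basis of\/ $\HP(A)$.
\end{theorem}

\begin{corollary}\label{cor2.8}
A finite-dimensional symmetric algebra $A$ with $\HH_n(A)=0$ for all $n>0$ is semisimple.
\end{corollary}

\begin{proof}
By Lemma \ref{lem2.3} and Theorem \ref{thm2.7}, every trace on $A$ is a linear combination of characters, so it vanishes on the radical. But a symmetrizing trace does not vanish on any non-zero ideal.
\end{proof}

\subsection{Vertex algebras and braiding maps}\label{sec2.3}

In a modular tensor category, write $\theta=\theta_se^{2\pi\ii N}$ with $\theta_s$ diagonalizable and $N$ nilpotent. Then $N\in Z(A)$, and $\theta_s$ is a scalar on each block. We define the braiding maps $\sS_{X,Y}$ by \eqref{e1.2}. By \eqref{e2.1}, the unipotent part of $m_{X,Y}$ is $e^{-2\pi\ii\sS_{X,Y}}$.

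Now let $V$ be a strongly finite vertex operator algebra. By a $V$-module, we mean a grading-restricted generalized module. These modules form a finite abelian category, which is semisimple exactly when $V$ is rational. It is a braided monoidal category with twist $\theta=e^{2\pi\ii L_0}$; see \cite{H,HLZ}.

\begin{theorem}[\cite{Mc}]\label{thm2.9}
If the category of modules over a strongly finite vertex operator algebra is rigid, then it is a modular tensor category.
\end{theorem}

In this case, $N$ is the nilpotent part of $L_0$. The universal intertwining operator $\cY$ with values in $X\otimes Y$ satisfies
\[
[L_0,\cY(a,z)]=\cY(L_0a,z)+(z\partial_z+\partial_\zeta)\cY(a,z)\,.
\]
Comparing nilpotent parts gives $\partial_\zeta\cY=-\sS_{X,Y}\cY$, which is \eqref{e1.3}. The coefficients of $\cY$ span $X\otimes Y$. Hence $\cY$ involves $\zeta$ if and only if $\sS_{X,Y}\ne0$.

\section{Fusion Algebras as Jacobian Rings}\label{sec3}

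After stating the main theorem, we attach in Section \ref{sec3.2} a cohomology group to any central element that annihilates a module. In Section \ref{sec3.3}, we construct a resolution that computes this group for the twist of a Drinfeld center. In Section \ref{sec3.4}, we identify the result with $\HP(A)$. Factorizability enters only in Section \ref{sec3.5}, where the same group is computed from the bar resolution.

\subsection{The Jacobian ring and the Hopf link}\label{sec3.1}

Let $A$ be a finite-dimensional algebra and $N\in Z(A)$. On the Hochschild cochains $\Hom_\CC(A^{\otimes n},A)$, we have the Hochschild differential $\delta$ and the operator of degree $-1$
\[
(\iota_Nf)(a_1,\dots,a_n):=\sum_{i=0}^n(-1)^if(a_1,\dots,a_i,N,a_{i+1},\dots,a_n)\,.
\]
They define a mixed complex, whose $\delta$-cohomology in degree $0$ is $Z(A)$.

\begin{definition}\label{def3.1}
We denote the periodic cohomology of this mixed complex by $\HH(A,N)$. The \emph{Jacobian ideal} $J(N)\subset Z(A)$ is the kernel of the canonical map $Z(A)\to\HH(A,N)$.
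\end{definition}

Note that $J(N)$ is an ideal, because $\delta$ and $\iota_N$ are $Z(A)$-linear. It contains $D(N)=(\delta+\iota_N)D$ for every derivation $D$ of $A$. The group $\HH(A,N)$ is the compactly supported Hochschild cohomology of the curved algebra $(A,N)$; cf.\ \cite{CT}.

For a ribbon finite tensor category $\cC$, the \emph{Hopf link} is the ring homomorphism
\[
\Phi\colon\Gr\cC\to Z(A)\,,\qquad \Phi(Y)_X:=\ptr_Y(m_{Y,X})\,.
\]

\begin{theorem}\label{thm3.2}
Let\/ $\cC=A\text{-}\mathrm{mod}$ be a modular tensor category, and let $e^{2\pi\ii N}$ be the unipotent part of its twist, with $N$ nilpotent. Then the composition
\[
\Gr\cC\xrightarrow{\;\Phi\;}Z(A)\longrightarrow\HH(A,N)
\]
is bijective. In particular, $Z(A)\to\HH(A,N)$ is surjective, and\/ $\Phi$ induces an isomorphism of algebras\/ $\Gr\cC\cong Z(A)/J(N)$.
\end{theorem}

\subsection{Resolutions with a homotopy}\label{sec3.2}

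Let $D$ be a finite-dimensional algebra and $w\in Z(D)$. Let $U,W$ be $D$-modules annihilated by $w$.

\begin{definition}\label{def3.3}
A \emph{$w$-resolution} of $U$ is a projective resolution $(P,d)$ of $U$, together with morphisms $h\colon P_n\to P_{n+1}$ such that $h^2=0$ and $dh+hd=w$.
\end{definition}

Since $w$ annihilates $W$, the space $\bigoplus_n\Hom_D(P_n,W)$ is a mixed complex. We denote its periodic cohomology by $H_w(U,W)$. It comes with a canonical map from $\Hom_D(U,W)$.

\begin{lemma}\label{lem3.4}
With the above notation, we have$:$
\begin{enumerate}
\item\label{w1} $H_w(U,W)$ and its canonical map do not depend, up to isomorphism, on the choice of a $w$-resolution.
\item\label{w2} They do not change if $w$ is multiplied by an invertible element of $Z(D)$.
\item\label{w3} They decompose as direct sums over the blocks of $D$. A block on which $w=0$ contributes $\bigoplus_n\Ext^n_D(U',W')$, where $U',W'$ are the components of $U,W$ in this block, and its canonical map is the inclusion of the term $n=0$.
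\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{w1} Let $K=D\oplus Dh$ be the dg algebra in which $h$ has homological degree $1$, commutes with $D$, and satisfies $h^2=0$ and $dh=w$. A $w$-resolution is a dg $K$-module $P$ with a surjective quasi-isomorphism onto $U$, where $h$ acts on $U$ by zero.

Choose a semifree resolution $F\to U$ over $K$ in non-negative degrees. Since $K$ is free over $D$, this is a $w$-resolution. The map $F\to U$ lifts to a morphism of dg $K$-modules $F\to P$. The lift is a homotopy equivalence of complexes of $D$-modules, so it induces a $d$-quasi-isomorphism of the mixed complexes. Now apply Lemma \ref{lem2.3}.

\eqref{w2} An invertible element of the finite-dimensional commutative algebra $Z(D)$ is a square $v^2$. If $(P,d,h)$ is a $w$-resolution, then $(P,d,v^2h)$ is a $v^2w$-resolution. Multiplication by $v^n$ on $\Hom_D(P_n,W)$ conjugates $d+v^2h$ to $v(d+h)$, which has the same kernel and image as $d+h$. This conjugation is the identity in degree $0$.

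\eqref{w3} The decomposition is clear. On a block where $w=0$, part \eqref{w1} allows us to take $h=0$.
\end{proof}

\begin{example}\label{ex3.5}
Let $D=A\otimes_\CC A^{\mathrm{op}}$ and $w=N\otimes1-1\otimes N$ with $N\in Z(A)$. The bar resolution $P_n=A^{\otimes(n+2)}$ of the bimodule $A$ is a $w$-resolution, with
\[
h(a_0\otimes\cdots\otimes a_{n+1})=\sum_{i=0}^n(-1)^ia_0\otimes\cdots\otimes a_i\otimes N\otimes a_{i+1}\otimes\cdots\otimes a_{n+1}\,.
\]
Indeed, in $dh+hd$ all terms cancel in pairs, except those in which $N$ multiplies $a_0$ on the right or $a_{n+1}$ on the left. Hence $H_w(A,A)=\HH(A,N)$.
\end{example}

\subsection{Rotations}\label{sec3.3}

In this subsection and the next, $\cA=A\text{-}\mathrm{mod}$ is any pivotal finite tensor category. We put
\[
\cZ:=\cZ(\cA)\,,\qquad\Omega:=\Ind\one\,,
\]
and denote by $\sigma_W=\ptr_W(\gamma_W)$ the twist of $\cZ$. For $W\in\cZ$ and $X,Y\in\cA$, the \emph{rotation} is
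\begin{equation}\label{e3.1}
\begin{split}
r_{X,Y}\colon\Hom_\cA(Y\otimes X,W)&\to\Hom_\cA(X\otimes Y,W)\,,\\
f&\mapsto\ptr_Y\bigl(\gamma_Y(f\otimes1_Y)\bigr).
\end{split}
\end{equation}

\begin{lemma}\label{lem3.6}
The rotations are isomorphisms, natural in $X$, $Y$ and $W\in\cZ$, and they satisfy
\begin{equation}\label{e3.2}
r_{X,\one}=1\,,\qquad r_{X,Y\otimes Y'}=r_{X\otimes Y,Y'}\,r_{Y'\otimes X,Y}\,,
\end{equation}
as well as $r_{\one,Y}(f)=\sigma_Wf$. Conversely, for $W\in\cA$, every family of natural isomorphisms satisfying \eqref{e3.2} comes from a unique half-braiding on $W$.
\end{lemma}

\begin{proof}
By duality, the source and target of \eqref{e3.1} are $\Hom_\cA(X,Y^*\otimes W)$ and $\Hom_\cA(X,W\otimes Y^*)$. Under these identifications, $r_{X,Y}$ is composition with $\gamma_{Y^*}^{-1}$. By the Yoneda Lemma, natural isomorphisms $r$ thus correspond bijectively to natural isomorphisms $\gamma$. The pivotal structure is monoidal, so \eqref{e3.2} translates into the unit and hexagon axioms for $\gamma$. Finally, $r_{\one,W}(1_W)=\sigma_W$, and the formula for $r_{\one,Y}$ follows by naturality.
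\end{proof}

Fix an epimorphism $\ep\colon Q\to\one$ with $Q$ projective, and let
\[
P_n:=\Ind\bigl(Q^{\otimes(n+1)}\bigr)\,,\qquad
\Hom_\cZ(P_n,W)=\Hom_\cA\bigl(Q^{\otimes(n+1)},W\bigr).
\]
Define $d_i\colon P_n\to P_{n-1}$ by applying $\ep$ to the $i$-th factor. Since rotations are natural in $W$, there is a unique automorphism $t$ of $P_n$ such that
\[
f\circ t=r_{Q^{\otimes n},Q}(f)\,,\qquad f\in\Hom_\cZ(P_n,W)\,,\;\; W\in\cZ\,.
\]

\begin{proposition}\label{pro3.7}
The sequence $P$ is a paracyclic object with $t^{n+1}=\sigma$ on $P_n$. Its $b'$-complex is contractible, and\/ $\Cone(P)$ is a $(1-\sigma)$-resolution of\/ $\Omega$. Moreover, $\sigma_\Omega=1$.
\end{proposition}

\begin{proof}
The relation $d_it=td_{i-1}$ for $i\ge1$ expresses the naturality of $r_{X,Q}$ in $X$. The relation $d_0t=d_n$ follows from the naturality of $r_{X,Y}$ in $Y$ and from $r_{X,\one}=1$. By \eqref{e3.2}, the power $t^k$ represents $r_{Q^{\otimes(n+1-k)},Q^{\otimes k}}$; hence $t^{n+1}=\sigma$. In the same way, $\sigma_\Omega$ represents $r_{\one,\one}=1$.

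Consider the complex
\begin{equation}\label{e3.3}
\cdots\to Q^{\otimes3}\to Q^{\otimes2}\to Q\to\one\to0
\end{equation}
with differential $b$. Tensoring it on the right with $Q$ gives the $b'$-complex of $Q^{\otimes(\bullet+1)}$. Since $Q$ is projective, the epimorphism $\ep\otimes1\colon Q\otimes Q\to Q$ has a section $j$. The maps $(-1)^n1_{Q^{\otimes n}}\otimes j$ form a contracting homotopy for $b'$. Tensoring with $Q$ is exact and faithful, so \eqref{e3.3} is exact.

By Proposition \ref{pro2.1}\eqref{f1},\eqref{f3}, it follows that $(P,b)$ is a projective resolution of $\Omega$ and $(P,b')$ is contractible. Therefore $(\Cone(P),d)$ is also a projective resolution of $\Omega$. Lemma \ref{lem2.5} completes the proof.
\end{proof}

\subsection{The regular trace}\label{sec3.4}

For $X\in\cA$, let $E(X)$ be the tensor product in $\cA$ of $X$ with the regular module $A$. Right multiplication on $A$ makes $E(X)$ a bimodule. Since the tensor product is biexact, $E$ is an exact monoidal functor, and
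\[
X\otimes Y\cong E(X)\otimes_AY\,,\qquad E(X\otimes Y)\cong E(X)\otimes_AE(Y)\,,\qquad E(\one)=A\,.
\]

\begin{lemma}\label{lem3.8}
If $X$ is projective, then $E(X)$ is a projective bimodule.
\end{lemma}

\begin{proof}
The functor $E(X)\otimes_A-$ is exact, so $E(X)$ is projective as a right module. Hence, for all modules $Y,Y'$,
\[
\Ext^1_{A\otimes_\CC A^{\mathrm{op}}}\bigl(E(X),\Hom_\CC(Y,Y')\bigr)\cong\Ext^1_A(X\otimes Y,Y')\,.
\]
The right-hand side vanishes because $X\otimes Y$ is projective. Every simple bimodule has the form $\Hom_\CC(Y,Y')$, so the lemma follows.
\end{proof}

The contravariant functor $X\mapsto(\Tr E(X))^\vee$ is left exact. It is therefore represented by an object $R\in\cA$:
\begin{equation}\label{e3.4}
\Hom_\cA(X,R)=(\Tr E(X))^\vee.
\end{equation}
The flip of factors defines natural isomorphisms
\[
r_{X,Y}(f)(x\otimes y):=f(y\otimes x)\,,\qquad x\in E(X)\,,\;\;y\in E(Y)\,,
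\]
which satisfy \eqref{e3.2} and $r_{\one,Y}=1$. By Lemma \ref{lem3.6}, they make $R$ an object of $\cZ$ with $\sigma_R=1$.

A morphism $g\colon X\otimes Y\to Y$ determines an element $\chi(g)$ of \eqref{e3.4}, namely
\[
\chi(g)(x):=\tr_Y\bigl(v\mapsto g(x\otimes v)\bigr)\,,\qquad x\in E(X)\,.
\]
Here $\tr_Y$ is the trace on the vector space underlying the module $Y$. For $g\colon X'\otimes X\otimes Y\to Y$, the cyclicity of the trace gives
\begin{equation}\label{e3.5}
r_{X,X'}\chi(g)=\chi(1_X\otimes g)\,,
\end{equation}
where the trace on the right is taken over $X\otimes Y$. Put
\[
i_Y:=\chi(1_Y\otimes\ev_Y)\colon Y\otimes Y^*\to R\,.
\]
By duality and naturality in $X$, every $\chi(g)$ factors through the corresponding $i_Y$. In particular, the ordinary character of the $A$-module $Y$ is
\[
\chi_Y:=\chi(1_Y)=i_Y\coev_Y\in\Hom_\cA(\one,R)=(\Tr A)^\vee.
\]
Taking $g=\ev_Y\colon Y^*\otimes Y\otimes\one\to\one$ in \eqref{e3.5}, we find
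\begin{equation}\label{e3.6}
i_Y=r_{Y,Y^*}(i_\one\ev_Y)\,.
\end{equation}

\begin{lemma}\label{lem3.9}
The morphisms $i_Y$ identify $R$ with the coend $\int^YY\otimes Y^*$. The morphism $\Omega\to R$ in $\cZ$ adjoint to $i_\one$ is an isomorphism.
\end{lemma}

\begin{proof}
The family $i_Y$ is dinatural, again by cyclicity of the trace, so it defines a morphism from the coend to $R$. It is enough to show that this morphism becomes bijective after applying $\Hom_\cA(X,-)$ for every projective $X$.

The coend is a finite colimit, since it can be computed on a projective generator. Hence $\Hom_\cA(X,-)$ commutes with it, and we obtain the map
\[
\int^Y\Hom_A(M\otimes_AY,Y)\to(\Tr M)^\vee,\qquad M=E(X)\,,
\]
given by taking traces. This map is defined for all bimodules $M$ and is additive in $M$. For $M=A\otimes_\CC A$, it is the isomorphism $\int^Y\End_\CC(Y)\cong A^\vee$ given by matrix coefficients \cite[Section 1.10]{EGNO}. So it is bijective for every projective bimodule, and Lemma \ref{lem3.8} proves the first claim.

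Let $R'$ be the image of $\Omega\to R$. It is a subobject of $R$ in $\cZ$ that contains the image of $i_\one$. By \eqref{e3.6} and the naturality of rotations, it contains the images of all $i_Y$; hence $R'=R$. By Proposition \ref{pro2.1}\eqref{f3} and pivotality, $\Omega$ and $R$ have the same length in $\cA$. Thus $\Omega\to R$ is an isomorphism.
\end{proof}

\begin{proposition}\label{pro3.10}
There are isomorphisms
\[
\Ext^n_\cZ(\Omega,R)\cong\HH_n(A)^\vee,\qquad H_{1-\sigma}(\Omega,R)\cong\HP(A)\,.
\]
The classes of the characters $\chi_Y\in\Hom_\cA(\one,R)=\Hom_\cZ(\Omega,R)$ of the simple objects $Y$ form a basis of $H_{1-\sigma}(\Omega,R)$.
\end{proposition}

\begin{proof}
Let $M=E(Q)$, with the surjection $E(\ep)\colon M\to A$. By \eqref{e3.4},
\[
\Hom_\cZ(P_n,R)=C_n(M)^\vee
\]
in the notation of Example \ref{ex2.6}. By the definition of the half-braiding on $R$, this identification respects $d_i$ and $t$. Proposition \ref{pro3.7} then shows that the $b'$-complex of $C(M)$ is acyclic, that its $b$-complex is dual to a complex computing $\Ext_\cZ(\Omega,R)$, and that
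\[
H_{1-\sigma}(\Omega,R)=\HP(C(M))\,.
\]

Choose a bimodule map $A\otimes_\CC A\to M$ that lifts the product of $A$. Its tensor powers give a morphism of cyclic vector spaces $C(A\otimes_\CC A)\to C(M)$. They also give a morphism from the bar resolution of $A$ to the complex $M^{\otimes_A(\bullet+1)}$, lifting the identity of $A$.

The latter complex is obtained by applying $E$ to \eqref{e3.3}, so it is a projective bimodule resolution of $A$ by Lemma \ref{lem3.8}. Our morphism of resolutions is therefore a homotopy equivalence. After applying $\Tr$, it is a quasi-isomorphism of $b$-complexes that induces the identity on $\Tr A$. This proves the first isomorphism.

Both $b'$-complexes are acyclic, so the induced morphism of cones is a quasi-isomorphism for $d$. By Lemma \ref{lem2.3}, we get $\HP(C(M))\cong\HP(A)$, compatibly with the canonical maps from $(\Tr A)^\vee$. The last claim now follows from Theorem \ref{thm2.7}.
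\end{proof}

\begin{corollary}\label{cor3.11}
Let $\cZ'$ be a direct sum of blocks of $\cZ$ on which $\sigma$ is diagonalizable, and let $R'$ be the component of $R$ in $\cZ'$. Then $\Ext^n_\cZ(\Omega,R')=0$ for all $n>0$.
\end{corollary}

\begin{proof}
The twist is a scalar on each block of $\cZ'$. As $\sigma_R=1$, this scalar is $1$ whenever $R$ has a non-zero component in the block. By Lemma \ref{lem3.4}\eqref{w3}, $\bigoplus_n\Ext^n_\cZ(\Omega,R')$ is a direct summand of $H_{1-\sigma}(\Omega,R)$. By Proposition \ref{pro3.10}, the canonical map is surjective, so this summand consists of the term $n=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm3.2}}\label{sec3.5}

Let $\cA=\cC$ be modular. Combining \eqref{e2.2} with the duality functor in the second factor, we obtain an equivalence of abelian categories
\begin{equation}\label{e3.7}
\cZ\simeq A\text{-bimod}\,,\qquad X\otimes(X')^*\longleftrightarrow\Hom_\CC(X',X)\,.
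\end{equation}
We determine the images of $\Omega$, $\sigma$ and $\chi_Y$ under this equivalence.

\begin{lemma}\label{lem3.12}
Under \eqref{e3.7}, we have$:$
\begin{enumerate}
\item\label{m1} $\Omega\cong R$ corresponds to the regular bimodule $A;$
\item\label{m2} $\sigma$ corresponds to the central element $\theta\otimes\theta^{-1}$ of $A\otimes_\CC A^{\mathrm{op}};$
\item\label{m3} $\chi_Y\in\Hom_\cZ(\Omega,R)\cong\End_\cZ(\Omega)$ corresponds to $\Phi(Y^*)\in Z(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{m1} The object $\Omega$ corepresents the left exact functor $\Hom_\cC(\one,-)$ on $\cZ$. A left exact functor on a Deligne product is determined by its restriction to products of objects. On those, we have natural isomorphisms
\[
\Hom_\cC\bigl(\one,X\otimes(X')^*\bigr)\cong\Hom_A(X',X)\cong\Hom_{A\otimes_\CC A^{\mathrm{op}}}\bigl(A,\Hom_\CC(X',X)\bigr).
\]
Note that $a\in Z(A)$, viewed as an endomorphism of the bimodule $A$, acts on these spaces by composition with $a_X$.

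\eqref{m2} The functor \eqref{e2.2} is braided and pivotal, and the twist of $\cC^{\mathrm{rev}}$ is $\theta^{-1}$. Since $\theta_{(X')^*}=(\theta_{X'})^*$, the twist $\sigma$ acts on $\Hom_\CC(X',X)$ by $f\mapsto\theta_Xf\theta_{X'}^{-1}$.

\eqref{m3} Consider the endomorphism of $\Hom_\cC(\one,W)$, natural in $W\in\cZ$, given by
\[
f\mapsto r_{Y,Y^*}(f\ev_Y)\coev_Y=\ptr_{Y^*}\bigl(\gamma_{Y^*}(f\otimes1_{Y^*})\bigr).
\]
By \eqref{e3.6}, it sends the universal element $i_\one$ to $\chi_Y$. So it is the endomorphism induced by $\chi_Y$.

Now take $W=X\otimes X''$ with the half-braiding \eqref{e2.2}. The naturality of the braiding with respect to $f\colon\one\to X\otimes X''$ gives
\[
(1\otimes c_{Y^*,X''}^{-1})(f\otimes1_{Y^*})=(c_{Y^*,X}\otimes1)(1_{Y^*}\otimes f)\,.
\]
Hence $\gamma_{Y^*}(f\otimes1)=(m_{Y^*,X}\otimes1)(1\otimes f)$, and its partial trace over $Y^*$ is $(\Phi(Y^*)_X\otimes1)f$.
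\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3.2}]
Let $A=\bigoplus_\beta A_\beta$ be the block decomposition, and put $w=N\otimes1-1\otimes N$. The bimodule $A$ is supported on the summands $A_\beta\otimes_\CC A_\beta^{\mathrm{op}}$. The diagonalizable part of $\theta$ is a scalar on $A_\beta$, so on these summands Lemma \ref{lem3.12}\eqref{m2} gives
\[
1-\sigma=1-e^{2\pi\ii w}=-2\pi\ii\,w\,(1+\pi\ii w+\cdots)\,.
\]
As $w$ is nilpotent, this is $w$ times an invertible central element. By Lemma \ref{lem3.4} and Example \ref{ex3.5},
\[
H_{1-\sigma}(\Omega,R)\cong H_w(A,A)=\HH(A,N)\,,
\]
compatibly with the canonical maps. Proposition \ref{pro3.10} and Lemma \ref{lem3.12}\eqref{m3} now show that the classes of $\Phi(Y^*)$, for $Y$ simple, form a basis of $\HH(A,N)$. Since duality permutes the simple objects, the theorem is proved.
\end{proof}

\section{Applications and Examples}\label{sec4}

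We apply the results of Section \ref{sec3} first to modular categories and vertex algebras, and then to categories without a twist, which is the generality needed for Hopf algebras. We close with symplectic fermions, where the Jacobian ideal can be written down.

\subsection{Existence of logarithms}\label{sec4.1}

\begin{theorem}\label{thm4.1}
A block of a modular tensor category is semisimple if and only if the twist is diagonalizable on it. Every non-semisimple block contains a projective direct summand of a product $X\otimes T$ of two simple objects, on which $\sS_{X,T}$ is non-zero.
\end{theorem}

\begin{proof}
A nilpotent central element vanishes on a semisimple block. Conversely, suppose that $N=0$ on the block $A_\beta$. By Lemma \ref{lem3.4}\eqref{w3}, the sum of the Hochschild cohomology groups $\HH^n(A_\beta,A_\beta)$ is a direct summand of $\HH(A,N)$. The map $Z(A)\to\HH(A,N)$ is surjective by Theorem \ref{thm3.2}, so these groups vanish for $n>0$. The algebra $A_\beta$ is symmetric by Proposition \ref{pro2.1}\eqref{f4}, and hence
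\[
\HH_n(A_\beta)^\vee\cong\HH^n(A_\beta,A_\beta^\vee)\cong\HH^n(A_\beta,A_\beta)=0\,,\qquad n>0\,.
\]
By Corollary \ref{cor2.8}, $A_\beta$ is semisimple.

Therefore, a non-semisimple block contains an indecomposable projective object $P$ with $N_P\ne0$. Let $T$ be a simple projective object, which exists by Proposition \ref{pro2.1}\eqref{f5}. Then $P$ is a quotient, and hence a summand, of $P\otimes T^*\otimes T$. Tensoring with $T$ splits every short exact sequence, so this object is the direct sum of the products $X\otimes T$ over the composition factors $X$ of $P\otimes T^*$. Thus $P$ is a summand of one of them. Since $N$ vanishes on simple objects, $\sS_{X,T}=-N_{X\otimes T}$ restricts to $-N_P\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.1}]
By Theorem \ref{thm2.9}, we can apply Theorem \ref{thm4.1} to the category of $V$-modules. This gives the last assertion of the theorem and the implication (iii)$\Rightarrow$(i). If $V$ is rational, then $N=0$, which gives (ii) and (iii). If (ii) holds, then the block of $V$ is semisimple. Hence $V$ is projective, and (i) follows from Proposition \ref{pro2.1}\eqref{f1}.
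\end{proof}

\begin{remark}\label{rem4.2}
In the projective action of $SL_2(\ZZ)$ on $Z(A)$ constructed in \cite{Ly}, a Dehn twist acts as multiplication by $\theta$. By Theorem \ref{thm4.1}, this action has infinite image whenever $\cC$ is not semisimple. In the semisimple case, the image is finite \cite{NS}.
\end{remark}

\subsection{Categories and Hopf algebras of finite exponent}\label{sec4.2}

The Drinfeld center of a finite tensor category need not be pivotal. We deal with this by adjoining a twist, as in \cite{RT}.

Let $\cC=A\text{-}\mathrm{mod}$ be a braided finite tensor category. Recall that its identity functor has a canonical automorphism $\vartheta$, defined by
\[
\ev_Xm_{X^*,X}=\ev_X(1\otimes\vartheta_X^{-1})\,.
\]
It satisfies $\vartheta_{X\otimes Y}=m_{X,Y}^2(\vartheta_X\otimes\vartheta_Y)$ and $\vartheta_{X^*}=(\vartheta_X)^*$. For a quasitriangular Hopf algebra with Drinfeld element $u$, it is the action of $(uS(u))^{-1}$.

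Let $\widetilde\cC$ be the category of pairs $(X,\eta)$, where $\eta$ is an automorphism of $X$ with $\eta^2=\vartheta_X$. It is a ribbon finite tensor category, with
\[
(X,\eta)\otimes(Y,\eta')=\bigl(X\otimes Y,\,m_{X,Y}(\eta\otimes\eta')\bigr)\,,\qquad(X,\eta)^*=(X^*,\eta^*)\,.
\]
Its braiding is that of $\cC$, and the twist of $(X,\eta)$ is $\eta$.

Fix a square root $\eta_0\in Z(A)$ of $\vartheta$. As an abelian category, $\widetilde\cC=\cC_1\oplus\cC_2$, where $\cC_1$ and $\cC_2$ are the copies of $\cC$ on which $\eta=\eta_0$ and $\eta=-\eta_0$. Thus $\widetilde\cC$ is the category of modules over $A\times A$. Tensoring on either side with the invertible object $\kappa:=(\one,-1)$ sends $(X,\eta)$ to $(X,-\eta)$, and so exchanges $\cC_1$ and $\cC_2$.

\begin{theorem}\label{thm4.3}
A factorizable finite tensor category in which all $m_{X,Y}$ are diagonalizable is semisimple.
\end{theorem}

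\begin{proof}
Denote the category by $\cC$. We apply Sections \ref{sec3.3} and \ref{sec3.4} to $\cA=\widetilde\cC$, so that $\cZ=\cZ(\widetilde\cC)$.

For $W\in\cZ$, we have $W\otimes\kappa=\kappa\otimes W$. We can therefore regard $\gamma_\kappa$ as an automorphism $s_W$ of $W$. The hexagon axiom, applied to $\kappa\otimes\kappa=\one$ and to $X\otimes\kappa=\kappa\otimes X$, shows that $s_W^2=1$ and that $s_W$ is a morphism in $\cZ$. It is natural in $W$, and $s_{W\otimes W'}=s_W\otimes s_{W'}$. Hence $\cZ=\cZ_+\oplus\cZ_-$ according to the sign of $s$, and $\cZ_+$ is a finite tensor subcategory.

We claim that $\sigma$ is diagonalizable on $\cZ_+$. Every object of $\widetilde\cC$ has the form $(X_1,\eta_0)\oplus\bigl((X_2,\eta_0)\otimes\kappa\bigr)$. So, for $W\in\cZ_+$, the morphism $\gamma_{(X,\eta)}$ does not depend on $\eta$, and it defines a half-braiding in $\cC$. This gives a faithful braided functor
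\[
\cZ_+\to\cZ(\cC)\simeq\cC\boxtimes\cC^{\mathrm{rev}}.
\]
The squared braiding of the target is diagonalizable. Indeed, it equals $m\boxtimes m^{-1}$ on products of objects, and every object is a quotient of such a product. The squared braiding of $\cZ_+$ is then diagonalizable as well, and the claim follows from Lemma \ref{lem2.2}.

By Corollary \ref{cor3.11}, the involution $s_R$ acts as $-1$ on
\begin{equation}\label{e4.1}
\Ext^n_\cZ(\Omega,R)=\Ext^n_{\widetilde\cC}(\one,R)\,,\qquad n>0\,.
\end{equation}
On the other hand, Lemma \ref{lem3.9} gives a decomposition $R=R_1\oplus R_2$ in $\widetilde\cC$, where $R_j$ is the sum of the images of $i_Y$ for $Y\in\cC_j$. We show that $s_R$ exchanges these summands.

By \eqref{e3.1}, the rotation $r_{X',\kappa}$ is composition with $\pm s_R$, the sign being the dimension of $\kappa$. The same is true of $r_{\kappa,X'}$, which is its inverse by \eqref{e3.2} and $\sigma_R=1$. Apply \eqref{e3.5} with $X=\kappa$, $X'=Y\otimes Y^*\otimes\kappa$ and $g=1_Y\otimes\ev_Y$. We obtain
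\[
s_R\,i_Y=\pm\chi(1_\kappa\otimes g)\,,
\]
and the right-hand side factors through $i_{\kappa\otimes Y}$. Hence $s_R$ exchanges $R_1$ and $R_2$.

An operator that exchanges two complementary subspaces can equal $-1$ only if both are zero. Thus \eqref{e4.1} vanishes. By Proposition \ref{pro3.10}, $\HH_n(A\times A)=0$ for $n>0$, and therefore $\HH_n(A)=0$ for $n>0$. The algebra $A$ is symmetric by Proposition \ref{pro2.1}\eqref{f4}, so it is semisimple by Corollary \ref{cor2.8}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.3}]
If $\cA$ is semisimple, then so is $\cZ(\cA)$ by \cite[Theorem 9.3.2]{EGNO}. Its squared braiding then has finite order by Vafa's theorem \cite{E}.

Conversely, an operator of finite order is diagonalizable, so $\cZ(\cA)$ is semisimple by Theorem \ref{thm4.3}. Its unit is then projective. By Proposition \ref{pro2.1}\eqref{f2}, the unit of $\cA$ is projective, and $\cA$ is semisimple.

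Finally, let $H$ be a finite-dimensional Hopf algebra in characteristic zero. It is defined over a finitely generated field, which embeds in $\CC$. Neither the exponent nor semisimplicity is affected by extension of scalars, so we may assume that the ground field is $\CC$. By \cite[Theorem 2.5]{EG1}, the exponent of $H$ is the order of $\mathcal R_{21}\mathcal R$, where $\mathcal R$ is the universal $R$-matrix of the Drinfeld double of $H$. This is the order of the squared braiding of $\cZ(H\text{-}\mathrm{mod})$.
\end{proof}

\subsection{Symplectic fermions}\label{sec4.3}

Let $\Lambda$ be the exterior algebra on generators $\xi_1,\dots,\xi_p,\eta_1,\dots,\eta_p$, the zero modes of $p\ge1$ pairs of symplectic fermions. The corresponding modular tensor category \cite{Ru} has two semisimple blocks and one block formed by $\Lambda$-supermodules. Thus
\[
A=\bigl(\Lambda\rtimes\langle g\rangle\bigr)\times\CC\times\CC\,,
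\]
where $g$ is the parity involution. After rescaling the generators, $N=\sum_i\xi_i\eta_i$. On a product of two $\Lambda$-supermodules, \eqref{e1.2} becomes
\[
\sS=\sum_{i=1}^p(\eta_i\otimes\xi_i-\xi_i\otimes\eta_i)\,.
\]
Up to normalization, this is the braiding map of the logarithmic vertex algebra of symplectic fermions \cite{BV1}.

The center of the first block is $\Lambda^{\mathrm{even}}\oplus\CC gN^p$. For each odd $y\in\Lambda$, there is a derivation of $A$ that sends $\xi_i$ to $y$ and annihilates $g$ and the other generators. It sends $N$ to $y\eta_i$. In the same way, we get $\xi_iy\in J(N)$. Hence $J(N)$ contains all even elements of $\Lambda$ without constant term.

These elements span a subspace of codimension $4$ in $Z(A)$, and there are $4$ simple objects. By Theorem \ref{thm3.2}, this subspace is all of $J(N)$, and
\[
\Gr\cC\cong\CC[x]/(x^2)\times\CC\times\CC\,,\qquad x=gN^p.
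\]
This agrees with the known fusion rules, which are generated by a simple current $\Pi$ and a twisted module $T$ with $\Pi^2=1$ and $T^2=2^{2p-1}(1+\Pi)$ in $\Gr\cC$. Note that the dimension of $Z(A)$ grows exponentially with $p$, while that of its Jacobian quotient stays equal to $4$.

\begin{remark}\label{rem4.4}
Two of our hypotheses cannot be dropped. The category of $\Lambda$-supermodules with its symmetric braiding is not semisimple and has $m=1$, so Theorem \ref{thm4.3} needs factorizability. In characteristic $\ell>0$, the group algebra of $\ZZ/\ell\ZZ$ has exponent $\ell$ and is not semisimple, so Theorem \ref{thm1.3} needs characteristic zero.
\end{remark}

\end{document}
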